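\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{prob}{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\map}{\dashrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
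\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Non-rational linear quotients by groups of order $pq$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every sufficiently large prime $p$ we find infinitely many primes $q$ such that the faithful irreducible complex representations of the non-abelian group of order $pq$ have non-rational quotients. These quotients are retract rational. The proof restricts the Mori fiber spaces birational to them, starting from a property of ideal classes of cyclotomic fields.
\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\C$. By a \emph{linear quotient} we mean a variety $V/G$, where $V$ is a finite-dimensional representation of a finite group $G$. The question whether such varieties are rational goes back to Burnside and Noether; see \cite{CTS} for a survey. For abelian groups the answer is positive, by a theorem of Fischer \cite{Fis}. The first counterexamples were found by Saltman \cite{Sal84a}, and further ones by Bogomolov \cite{Bog} and Peyre \cite{Pey}. They are detected by unramified cohomology, so they are not even retract rational.

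Among the simplest non-abelian groups are the groups $G=\Z/q\rtimes\Z/p$, where $p$ and $q$ are primes and $q\equiv 1 \pmod p$. A faithful irreducible representation $V$ of such a group has dimension $p$. In suitable coordinates $x_i$, $i\in\Z/p$, two generators act by
\begin{equation}\label{eq:rep}
\gamma(x_i)=\varepsilon^{a^i}x_i,\qquad \sigma(x_i)=x_{i+1},
\end{equation}
where $\varepsilon$ is a primitive $q$-th root of unity and $a$ has order $p$ modulo $q$. By \cite[Theorem 3.5]{Sal82} and \cite{Sal84b} the quotient $V/G$ is retract rational. Hence neither unramified cohomology nor the decomposition of the diagonal can obstruct its rationality.

\begin{prob}
Are the linear quotients by groups of order $pq$ rational?
\end{prob}

The known results are positive, and they depend on the arithmetic of $\Z[\zeta]$, where $\zeta$ is a primitive $p$-th root of unity. Haeuslein \cite{Hae} proved rationality for $p<23$, that is, when the class number $h_p$ of $\Z[\zeta]$ equals one. Kang and Zhou \cite{KZ} proved it for the regular representation whenever the ideal $\mathfrak q=(q,\zeta-a)$ is principal. Ideals of this kind also appear in Swan's counterexample to Noether's problem over $\Q$ \cite{Swa}, but his obstruction comes from the Galois group of the ground field and is not available over $\C$. We show that the answer to the problem is nevertheless negative, and that for large $p$ it is negative for most $q$.

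\begin{thm}\label{thm:main}
For every sufficiently large prime $p$ there are infinitely many primes $q\equiv1\pmod p$ such that $V/G$ is non-rational for every faithful irreducible representation $V$ of the non-abelian group $G$ of order $pq$. More precisely, this holds for a set of primes $q$ whose density among the primes congruent to $1$ modulo $p$ is at least $1-2^{11p}/h_p$. This bound tends to $1$ as $p\to\infty$.
\end{thm}

\begin{cor}\label{cor:retract}
There exist linear quotients which are retract rational but not rational.
\end{cor}

So at least one of the implications ``rational $\Rightarrow$ stably rational $\Rightarrow$ retract rational'' is strict for linear quotients. We do not determine which one. In particular, we do not decide the rationality of the quotient of the regular representation of $G$.

A related classical question concerns the invariants of a single monomial automorphism of finite order, see \cite{Hae,Haj}. The same proof answers it as well.

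\begin{thm}\label{thm:monomial}
For every sufficiently large prime $p$ there is an element $\sigma\in\mathrm{GL}_{p-1}(\Z)$ of order $p$ such that, for its action on the torus $T=\G_m^{p-1}$, neither $T/\langle\sigma\rangle$ nor $T/\langle\sigma\rangle\times\P^1$ is rational.
\end{thm}

Both theorems follow from a description of Mori fiber structures, Theorem \ref{thm:standard}. It shows that a Mori fiber space birational to $V/G$ has a base of dimension $0$, $1$ or $p-1$, and that in the first case its class group has an element of order $p$.

Let us outline the argument. The variety $V/G$ is birational to the quotient of a $p$-dimensional torus by $\sigma$. The function $x_0\cdots x_{p-1}$ defines a pencil on this torus, whose members are cosets of the torus $T$ with character lattice $\mathfrak q$. A counting argument shows that most ideal classes have a property which we call \emph{wideness}. For a wide class, vanishing theorems force Laurent polynomials on $T$ to have very mild singularities compared with the size of their Newton polytopes. We run a relative Minimal Model Program on a resolution of the pencil, and follow the resulting Mori fiber space through an arbitrary chain of Sarkisov links. On every Fano variety met along the way, the covering defined by $\sigma$ turns out to be unramified in codimension one. So the chain never reaches $\P^p$.

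The principle that a large finite subgroup of a torus forces Sarkisov links to be toric appears, for equivariant links, in the work of Cheltsov, Dubouloz and Kishimoto \cite{CDK}. Vanishing theorems were used to relate singularities of invariant divisors to semi-invariants of low degree by Cheltsov and Shramov \cite{CS}. The links we consider are not assumed to be equivariant for any group.

Section \ref{sec:prelim} collects the results from birational geometry which we use. Wide ideals are studied in Section \ref{sec:wide}, and the resulting estimates for valuations are proved in Section \ref{sec:frames}. Section \ref{sec:adapted} applies them to weak Fano varieties. The theorems are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

We follow \cite{KM} for the terminology of the Minimal Model Program. The total space of a Mori fiber space is projective, $\Q$-factorial and terminal. A \emph{weak Fano variety} is a projective klt variety with nef and big anticanonical divisor. This divisor is then semiample.

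\subsection{Models and log discrepancies}

A \emph{model} of a function field $F$ is a normal projective variety together with an identification of its function field with $F$. Let $\omega$ be a nonzero rational differential form of top degree. For a divisorial valuation $v$ with value group $\Z$ we put $A_\omega(v)=1+\ord_v\omega$, and we extend $A_\omega$ by homogeneity to non-negative rational multiples of such valuations. By the Hurwitz formula, $A_\omega$ is compatible with restriction of valuations along finite field extensions. If $\omega=d\log z_1\wedge\dots\wedge d\log z_k$ then $A_\omega\geq0$. If moreover $F=\C(z_1,\dots,z_k)$, then $A_\omega(v)=0$ exactly when $v$ is monomial in $z_1,\dots,z_k$.

For a model $W$ we identify $H^0(W,-mK_W)$ with
\[
L_m(W)=\{f\in F^*:\ \dv_W(f)\geq m\dv_W(\omega)\}\cup\{0\}.
\]
For a finite-dimensional space $L$ of functions we write $v(L)=\min_{f\in L}v(f)$. If $-mK_W$ is Cartier and base point free, then the log discrepancy of $v$ with respect to $W$ is
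\begin{equation}\label{eq:discrepancy}
a_W(v)=A_\omega(v)-\tfrac1m v(L_m(W)).
\end{equation}
The model $W$ is \emph{$\frac12$-lc} if $a_W(v)\geq\frac12$ for all divisorial valuations $v$ with value group $\Z$.

\subsection{Direct images and conic bundles}

The next lemma is a standard consequence of Koll\'ar's vanishing theorem.

\begin{lem}[Global generation]\label{lem:generation}
Let $\varphi\colon Y\to P$ be a surjective morphism of projective varieties, with $Y$ smooth, and let $H$ be a very ample divisor on $P$. Let $Q\sim_\Q-a\varphi^*H$ be a $\Q$-divisor with simple normal crossing support. Then the sheaf
\[
\varphi_*\cO_Y(K_Y+\lceil Q\rceil)\otimes\cO_P\bigl((\lfloor a\rfloor+\dim P+1)H\bigr)
\]
is globally generated.
\end{lem}

\begin{proof}
For an integer $j>a$ we have $\lceil Q\rceil+j\varphi^*H\sim_\Q(\lceil Q\rceil-Q)+(j-a)\varphi^*H$. By \cite[Theorem 10.19]{Kol} the twist of the direct image by $jH$ has no higher cohomology. We conclude by Castelnuovo--Mumford regularity \cite[Theorem 1.8.5]{Laz}.
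\end{proof}

We also need the following theorem of Han, Jiang and Luo \cite{HJL}. It is important for us that the constant does not depend on the dimension.

\begin{thm}[Bases of conic bundles]\label{thm:HJL}
The base of a Mori fiber space of relative dimension one is $\frac12$-lc.
\end{thm}

\subsection{Sarkisov links}

We use the theorem of Hacon and McKernan \cite{HM} in the following form.

\begin{thm}[Sarkisov program]\label{thm:Sarkisov}
Any two Mori fiber spaces whose total spaces are models of $F$ are joined by a finite chain of such spaces, in which consecutive members $W_1\to S_1$ and $W_2\to S_2$ are related as follows. There are contractions $S_i\to B$ and a $\Q$-factorial terminal model $Z$ with a contraction $Z\to B$, such that $\rho(Z/B)=2$, the divisor $-K_Z$ is nef and big over $B$, and the maps $Z\map W_i$ are defined over $B$ and extract no divisors.
\end{thm}

Indeed, by \cite[Definition 3.1 and Theorem 4.28]{BLZ} each link comes from a rank two fibration $Z\to B$. This is a relative Mori dream space with $-K_Z$ big over $B$, such that the output of any MMP over $B$, for any divisor, is terminal. In particular, a $(-K_Z)$-MMP over $B$ contracts no divisor, and we replace $Z$ by its output.

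\section{Wide ideals}\label{sec:wide}

From now on $p\geq67$ is a prime and $n=p-1$. A generator $\sigma$ of the cyclic group of order $p$ acts on ideals of $\Z[\zeta]$ as multiplication by $\zeta$. For a nonzero ideal $M$ we put
\[
N=\Hom(M,\Z),\qquad N^\sharp=\{u\in N_\Q:\ \sigma u-u\in N\},
\]
where the action on $N$ is defined by $\langle\sigma\mu,\sigma u\rangle=\langle\mu,u\rangle$. Equivalently, $N^\sharp$ consists of the functionals which are integral on $(\sigma-1)M$. The representation $N_\Q$ is irreducible over $\Q$. So for $u\neq0$ the vectors $\sigma^iu$, $i\in\Z/p$, span $N_\Q$, and their sum is zero.

\begin{defn}[A wide ideal]
A nonzero ideal $M$ is \emph{wide} if for all nonzero $\mu\in M$ and $u\in N^\sharp$ we have
\[
\sum_{i\in\Z/p}|\langle\mu,\sigma^iu\rangle|>62p.
\]
\end{defn}

This property depends only on the class of $M$. It does not change when $\sigma$ is replaced by another generator, so it is preserved by the Galois group of $\Q(\zeta)$.

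\begin{prop}[Most classes are wide]\label{prop:count}
At most $2^{11p}$ ideal classes of $\Z[\zeta]$ are not wide.
\end{prop}

\begin{proof}
Suppose that the inequality fails for $\mu$ and $u$. For $y\in M$ put $\varphi(y)=\sum_i\langle y,\sigma^iu\rangle\zeta^i$. The coefficients $\langle y,\sigma^iu\rangle$ have a common fractional part and $\sum_i\zeta^i=0$, so we may replace them by their integral parts. Thus $\varphi$ is a $\Z[\zeta]$-linear map $M\to\Z[\zeta]$. If $\varphi(y)=0$ then the coefficients are equal and have sum zero, so $y=0$. Hence $M$ is isomorphic to an ideal containing the nonzero element
\[
\alpha=\varphi(\mu)=\sum_i k_i\zeta^i,\qquad k_i\in\Z,\quad\sum_i|k_i|\leq63p.
\]
There are at most $2^p\binom{64p}{p}\leq2^{9p}$ such elements. The norm of $\alpha$ is at most $(63p)^{n}<p^{2p}$, and every nonzero prime ideal has norm at least $p$. So $(\alpha)$ has at most $2p$ prime factors, counted with multiplicities, and $\alpha$ lies in at most $2^{2p}$ ideals.
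\end{proof}

The \emph{support} of a Laurent polynomial $g\in\C[M]$ is the set of exponents occurring in it.

\begin{prop}[Singularities of Laurent polynomials]\label{prop:lct}
Let $M$ be wide and let $T=\Spec\C[M]$. Let $g\in\C[M]$ and $u\in N^\sharp$ be nonzero, and let $\beta>0$ be a rational number such that $\langle\mu,\sigma^iu\rangle\geq-\beta$ for all $i$ and all $\mu$ in the support of $g$. Then the pair $(T,\frac{30}{\beta}\dv g)$ is klt.
\end{prop}

\begin{proof}
The map $\mu\mapsto(\langle\mu,\sigma^iu\rangle)_i$ embeds $M$ with finite index into the lattice
\[
M_1=\Bigl\{(a_i)\in\Q^p:\ \sum_i a_i=0,\ a_i-a_j\in\Z\Bigr\}\cong\Z^p/\Z(1,\dots,1).
\]
This is the character lattice of $T_1=\{x_0\cdots x_n=1\}\subseteq\A^p$. A character $(a_i)$ is the restriction of a monomial of degree at most $d$ if and only if $a_i\geq-d/p$ for all $i$. The closure of $T_1$ in $\P^p$ is the normal hypersurface $P=\{x_0\cdots x_n=z^p\}$, and $\omega_P\cong\cO_P(-1)$. By assumption $g$ defines a divisor $D\in|\cO_P(d)|$ with $d\leq p\beta$.

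Put $c=30/\beta$ and let $\cJ\subseteq\C[M_1]$ be the multiplier ideal of $(T_1,cD|_{T_1})$. Let $\varphi\colon Y\to P$ be a log resolution of $(P,D)$. The sheaf $\varphi_*\cO_Y(K_Y+\lceil-c\varphi^*D\rceil)$ is contained in $\omega_P$ and restricts to $\cJ\omega_{T_1}$ on $T_1$. Since $cd\leq30p$, Lemma \ref{lem:generation} shows that $\cJ$ contains the restriction $g_1\neq0$ of a polynomial of degree at most $31p$.

The ideal $\cJ$ is invariant under the Galois group of the \'etale covering $T_1\to T$. Replacing $g_1$ by one of its isotypic components, we may assume that its support lies in a single coset of $M$. Any two points $(a_i)$, $(a_i')$ of this support satisfy
\[
\sum_i|a_i-a_i'|\leq\sum_i(a_i+31)+\sum_i(a_i'+31)=62p.
\]
As $M$ is wide, they coincide. So $g_1$ is a unit and $\cJ$ is trivial. Thus $(T_1,cD|_{T_1})$ is klt, and so is $(T,c\dv g)$.
\end{proof}

\section{Frames and their valuations}\label{sec:frames}

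Let $\wt F$ be a function field with an automorphism $\sigma$ of order $p$, and let $F=\wt F^\sigma$.

\subsection{Frames}

\begin{defn}[A frame]
A \emph{frame} is an identification of $\wt F$ with the function field $\C(\Lambda)$ of a torus $\T=\Spec\C[\Lambda]$, where $\Lambda$ is a lattice of rank $p$ with an action of $\sigma$, such that:
\begin{enumerate}[(a)]
\item $\sigma(x^\lambda)\in\C^*x^{\sigma\lambda}$ for all $\lambda\in\Lambda$;
\item $\Lambda^\sigma=\Z\tau$ has rank one, and $M=\Lambda/\Z\tau$ is isomorphic to a wide ideal.
\end{enumerate}
The frame is \emph{split} if $\Lambda=M\oplus\Z\tau$ equivariantly and $\sigma(x^\lambda)=x^{\sigma\lambda}$ for all $\lambda$.
\end{defn}

Fix a frame. The kernel $\Lambda^0$ of $1+\sigma+\dots+\sigma^n$ on $\Lambda$ embeds into $M$, and $(\sigma-1)M\subseteq\Lambda^0\subseteq M$. Since $(\sigma-1)M$ has index $p$ in $M$, one of the inclusions is an equality. In particular, $\Lambda^0\cong M$; this does not use wideness.

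Put $t=x^\tau$ and $E=\C(t)$. We have $\sigma(t)\in\C^*t$, so $\sigma$ acts on the projective line with coordinate $t$ and fixes $0$ and $\infty$. The ring
\[
R=\C[\Lambda]\otimes_{\C[t^{\pm1}]}E=\bigoplus_{\mu\in M}R_\mu
\]
is a Laurent polynomial ring over $E$, and each $R_\mu$ has dimension one over $E$. The \emph{support} of $f=\sum f_\mu\in R$ is the set of those $\mu$ for which $f_\mu\neq0$. For $u\in N_\Q$ and $f\neq0$ we define the \emph{height}
\[
\hgt_u(f)=\max\{-\langle\mu,u\rangle:\ f_\mu\neq0\},
\]
and for a finite-dimensional $\C$-subspace $L\subseteq R$ we let $\hgt_u(L)$ be the largest height of a nonzero element. If $f\in R\cap F$ then the support of $f$ is $\sigma$-stable. In this case $\hgt_{\sigma u}(f)=\hgt_u(f)$, and this number is positive when $u\neq0$ and $f\notin E$.

A translation invariant volume form $\omega$ on $\T$ is fixed by $\sigma$, because $p$ is odd. So it descends to $F$. We use this form to define the spaces $L_m(W)$, and we write $A=A_\omega$.

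\subsection{The defect of a valuation}

By a \emph{divisor} of $\wt F$ we mean a divisorial valuation $v$ of $\wt F$, normalized so that $v(F^*)=\Z$. It is \emph{unramified} if $v(\wt F^*)=\Z$. We attach to $v$ the following data.

The vector $u(v)\in N_\Q$ is defined by $\langle\lambda,u(v)\rangle=v(x^\lambda)$ for $\lambda\in\Lambda^0$. If $v$ is trivial on $E$ then we call $v$ \emph{horizontal} and put $r(v)=0$. Otherwise $v|_E=r(v)\ord_b$ for some $b\in\P^1$ and $r(v)>0$, and we say that $v$ \emph{lies over} $b$. For a nonzero $f\in R_\mu$ we have $f^p=c\,x^{p\mu}$, where $p\mu\in\Lambda^0$ and $c\in E^*$. With $d_b(f)=\frac1p\ord_b c$ we get
\begin{equation}\label{eq:value}
v(f)=\langle\mu,u(v)\rangle+r(v)d_b(f),\qquad\sum_{b\in\P^1}d_b(f)=0.
\end{equation}

The formula $\bar v(\sum f_\mu)=\min v(f_\mu)$ defines a valuation $\bar v$ of $\wt F$, possibly trivial, and $v\geq\bar v$ on $R$. We call $v$ \emph{homogeneous} if $v=\bar v$, and \emph{ordinary} if it corresponds to a prime ideal of height one of $R$. The \emph{defect} of $v$ is
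\[
\delta(v)=A(v)-A(\bar v).
\]

Put $s=t-b$ if $v$ lies over $b\neq\infty$, $s=1/t$ if $v$ lies over $\infty$, and $s=t$ if $v$ is horizontal. Let $\xi_1,\dots,\xi_n,t$ be the characters in a basis of $\Lambda$. Then $\bar v$ is the monomial valuation which agrees with $v$ on the coordinates $\xi_1,\dots,\xi_n,s$. The form $\omega_s=d\log\xi_1\wedge\dots\wedge d\log\xi_n\wedge d\log s$ differs from $\omega$ by a factor in $E^*$. Hence
\begin{equation}\label{eq:defect}
\delta(v)=A_{\omega_s}(v),\qquad
A(\bar v)=\begin{cases}r(v)&\text{if $v$ lies over $b\neq0,\infty$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{lem}[Properties of the defect]\label{lem:defect}
Let $v$ be a divisor of $\wt F$.
\begin{enumerate}[(a)]
\item We have $\delta(v)\geq0$, with equality if and only if $v$ is homogeneous.
\item If $v$ is ramified then $u(v)=0$ and $\delta(v)\geq2$. In particular, homogeneous and ordinary divisors are unramified.
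\item If $v$ is unramified then $\delta(v)\in\Z$, $u(v)\in N^\sharp$, and $\bar v$ is a non-negative integral multiple of a homogeneous divisor.
\item If $\bar v$ is trivial then either $v$ is ordinary and $\delta(v)=1$, or $\delta(v)\geq2$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from \eqref{eq:defect}.

(b) A ramified divisor is $\sigma$-invariant, so $u(v)=0$. Thus $v$ has a center on $T^0=\Spec\C[\Lambda^0]$. Since $\sigma$ acts trivially on the residue field of $v$, this center is one of the finitely many fixed points of $\sigma$. Choose local parameters $z_1,\dots,z_n$ at this point with $\sigma(z_j)=\zeta^jz_j$. We have $\wt F=F(z_1)$ and $z_1^p\in F$, so $v(z_1)\notin\Z$. Since $z_j/z_1^j\in F$, the positive numbers $v(z_j)$ represent all nonzero classes of $\frac1p\Z/\Z$. Up to a unit at the center, $\omega_s$ equals $dz_1\wedge\dots\wedge dz_n\wedge d\log s$. Therefore
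\[
\delta(v)\geq\sum_jv(z_j)\geq(p-1)/2\geq2.
\]
Homogeneous and ordinary divisors have defect at most $1$, so they are unramified.

(c) The valuations $v$ and $\bar v$ take integral values on $\wt F^*$. The claims follow from \eqref{eq:defect}, from the inclusion $(\sigma-1)M\subseteq\Lambda^0$ and from (b).

(d) By (b) we may assume that $v$ is unramified. It has a center on the regular scheme $\Spec R$, and $\delta(v)$ is its log discrepancy. The latter is at least the codimension of the center.
\end{proof}

\subsection{The main estimate}

\begin{prop}[Comparison of $v$ and $\bar v$]\label{prop:estimate}
Let $f\in R\cap F$ and $u\in N^\sharp$ be nonzero. Then every divisor $v$ of $\wt F$ satisfies
\[
v(f)\leq\bar v(f)+\tfrac1{30}\hgt_u(f)\,\delta(v).
\]
\end{prop}

\begin{proof}
We may assume that $f\notin E$. Put $\beta=\hgt_u(f)>0$ and $c=30/\beta$. The support of $f$ satisfies the assumption of Proposition \ref{prop:lct}, and this is the only property of $f$ we use. So we may multiply $f$ by an element of $E^*$ and assume that it is a Laurent polynomial in $\xi_1,\dots,\xi_n,s$, that is, a function on $T\times\G_m$, where $T=\Spec\C[M]$.

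Choose a smooth toric variety $Y$ with torus $T\times\G_m$, proper over $\A^1=\Spec\C[s]$, such that each cone of its fan lies in a cone of the normal fan of the Newton polytope of $f$. Let $\partial Y$ be the toric boundary. Then $\dv_Y f=D+D'$, where $D'$ is supported on $\partial Y$, and $D$ is effective and contains no orbit. We have $v(D')=\bar v(D')$ and $\bar v(D)=0$, so $v(D)=v(f)-\bar v(f)$.

Let $O$ be an orbit in the fiber $\{s=0\}$. Its stabilizer surjects onto the factor $\G_m$, so the quotient map $T\times\{1\}\to O$ is smooth and surjective. The pull-back of $D|_O$ is defined by an initial form of $f$, evaluated at $s=1$. This is a nonzero element of $\C[M]$ whose support is contained in that of $f$. By Proposition \ref{prop:lct} the pair $(O,cD|_O)$ is klt.

Near each of its points, $O$ is the transversal intersection of the components of $\partial Y$ passing through this point. Applying inversion of adjunction for log canonicity \cite{Kaw} to these components one at a time, we see that $(Y,\partial Y+cD)$ is log canonical near $\{s=0\}$. By properness it is log canonical over a neighborhood of $0\in\A^1$, hence at the generic point of the center of $v$. By \eqref{eq:defect} this gives $\delta(v)\geq c\,v(D)$.
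\end{proof}

\begin{lem}[Horizontal divisors]\label{lem:horizontal}
Let $L\subseteq R\cap F$ be a finite-dimensional space not contained in $E$, and let $w$ be the minimum of the positive integers $\hgt_u(L)$, $u\in N\setminus\{0\}$. Let $v$ be a horizontal divisor. If $v$ is ordinary, assume that $v(L)=0$. Then
\[
w\,(A(v)-1)\geq v(L).
\]
\end{lem}

\begin{proof}
For ordinary $v$ both sides vanish, so assume that $v$ is not ordinary. We have $A(v)=\delta(v)$ and $\bar v(L)=-\hgt_{u(v)}(L)$. Proposition \ref{prop:estimate}, applied to an element computing $\bar v(L)$ and to a vector computing $w$, gives
\[
A(v)-\tfrac1wv(L)\geq\tfrac1w\hgt_{u(v)}(L)+\tfrac{29}{30}\delta(v).
\]
If $u(v)\neq0$ then $v$ is unramified, so $u(v)\in N$ by \eqref{eq:value}, and the first term on the right is at least $1$. If $u(v)=0$ then $\bar v$ is trivial, and the second term exceeds $1$ by Lemma \ref{lem:defect}(d).
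\end{proof}

\begin{cor}[No intermediate fibrations]\label{cor:solid}
Let $W\to S$ be a contraction from a model of $F$, with $E^\sigma\subseteq\C(S)$ and $2\leq\dim S<\dim W$. Then its general fibers are not uniruled.
\end{cor}

\begin{proof}
We may assume that $W$ is smooth. Choose $g\in\C(S)$ transcendental over $E$ and write it as a quotient of coprime elements of $R$. These generate $\sigma$-stable ideals. Taking norms we get $g^p=f_1/f_0$, where $f_0,f_1\in R\cap F$ are coprime in $R$. Apply Lemma \ref{lem:horizontal} to their span $L$. A divisor $v$ which is trivial on $\C(S)$ is horizontal and satisfies $v(L)=v(f_0)$. Hence $\omega^{\otimes w}/f_0$ has no poles dominating $S$, and a general fiber carries a nonzero pluricanonical form.
\end{proof}

\section{Adapted models}\label{sec:adapted}

For a model $W$ of $F$ we denote by $\wt W$ its normalization in $\wt F$. We say that a divisor of $\wt F$ \emph{appears on $W$} if it corresponds to a prime divisor of $\wt W$.

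\begin{defn}[An adapted model]
A model $W$ of $F$ is \emph{adapted} to a frame if every divisor appearing on $W$ is homogeneous or ordinary.
\end{defn}

By Lemma \ref{lem:defect}(b), for an adapted model the covering $\wt W\to W$ is unramified in codimension one.

\begin{lem}[Ordinary divisors are not contracted]\label{lem:ordinary}
Every ordinary divisor appears on every adapted model $W$. In particular, $L_m(W)\subseteq R$.
\end{lem}

\begin{proof}
Suppose that the divisor of a prime element $g\in R$ does not appear on $W$. The group $\Hom(M,\C^*)$ acts on the graded ring $R$ and preserves homogeneous valuations. Since $g$ is not homogeneous, some translate $g'$ of $g$ is not proportional to $g$. Then $g'/g$ is a non-constant function without poles on $\wt W$, which is impossible.
\end{proof}

\subsection{Weak Fano models}

\begin{prop}[A criterion for adaptedness]\label{prop:criterion}
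Let $Z$ be a $\frac12$-lc weak Fano model of $F$, and let $-mK_Z$ be Cartier and base point free. Suppose that there are nonzero $\psi\in R\cap F$ and $u\in N^\sharp$ such that $\psi L_m(Z)\subseteq R$ and $\hgt_u(\psi L_m(Z))\leq10m$. Then $Z$ is adapted.
\end{prop}

\begin{proof}
Let $v$ appear on $Z$ and put $L=\psi L_m(Z)$. By Proposition \ref{prop:estimate} we have $v(L)\leq\bar v(L)+\frac m3\delta(v)$. Since $v(\psi)\geq\bar v(\psi)$, formula \eqref{eq:discrepancy} gives
\[
1=a_Z(v)\geq a_Z(\bar v)+\tfrac23\delta(v).
\]
So $\delta(v)<2$. By Lemma \ref{lem:defect} the divisor $v$ is unramified and $\delta(v)\in\{0,1\}$. If $\delta(v)=0$ then $v$ is homogeneous. If $\delta(v)=1$ then $a_Z(\bar v)\leq\frac13$. As $\bar v$ is an integral multiple of a divisor and $Z$ is $\frac12$-lc, $\bar v$ is trivial. Then $v$ is ordinary.
\end{proof}

\begin{lem}[Models fibered over the line]\label{lem:pencil}
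Let $Z$ be a $\frac12$-lc weak Fano model of $F$. Suppose that $Z$ is isomorphic in codimension one to a model $W$ on which the subfield $E^\sigma$ defines a morphism $W\to\P^1$ with Fano generic fiber. Then $Z$ is adapted.
\end{lem}

\begin{proof}
Let $-mK_Z$ be Cartier and base point free, and let $\psi\in R$ be a least common denominator of $L_m(Z)$. It generates a $\sigma$-stable ideal. Replacing $m$ by $pm$ and $\psi$ by its norm, we may assume that $\psi\in F$. Put $L=\psi L_m(Z)$. This space is not contained in $E$, because $-K_Z$ is big.

Every divisor $v$ appearing on $Z$ satisfies $v(L_m(Z))=m(A(v)-1)$. If it is ordinary then this number is zero, so $v(\psi)=v(L)=0$. With $w$ as in Lemma \ref{lem:horizontal}, we thus have
\[
(w-m)(A(v)-1)\geq v(\psi)
\]
for every horizontal $v$ appearing on $W$. So $(w-m)K_W$ is linearly equivalent to an effective divisor on the generic fiber. The latter is Fano, hence $w\leq m$, and Proposition \ref{prop:criterion} applies.
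\end{proof}

\begin{lem}[Heights on adapted Fano models]\label{lem:height}
Let $W$ be an adapted terminal Fano model of $F$. Then there is a nonzero $u\in N^\sharp$ such that $\hgt_u(f)\leq2m$ for all $m\geq1$ and all nonzero $f\in L_m(W)$.
\end{lem}

\begin{proof}
Let $f_\mu\neq0$ be a homogeneous component of $f\in L_m(W)\subseteq R$. For every homogeneous divisor $v$ appearing on $W$ we have $v(f_\mu)\geq m(A(v)-1)$. If some such $v$ is horizontal, this reads $\langle\mu,u(v)\rangle\geq-m$, and we take $u=u(v)$. Assume from now on that none of them is horizontal.

Over every $b\in\P^1$ there is a divisor appearing on $W$, and it is homogeneous. For all but finitely many $b$ it is unique and has $u=0$ and $r=1$. Choose one such divisor $v_b$ for each $b$, and put $u_b=u(v_b)$, $r_b=r(v_b)$. Divide the inequality for $v_b$ by $r_b$ and sum over $b$. By \eqref{eq:value} and \eqref{eq:defect} we get
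\begin{equation}\label{eq:sum}
\sum_b\frac{\langle\mu,u_b\rangle}{r_b}\geq m\Bigl(-2+\sum_b\Bigl(1-\frac1{r_b}\Bigr)\Bigr).
\end{equation}
We can cancel the contribution of any $\sigma$-orbit in $\P^1$ to the left hand side. For a free orbit we choose the divisors over its points to be conjugate. For a fixed point $b$ we average \eqref{eq:sum} over the conjugates of $v_b$.

Some point carries two divisors appearing on $W$. Indeed, otherwise $\sum u_b/r_b$ is $\sigma$-invariant, hence zero. For a sufficiently divisible nonzero $\lambda\in\Lambda^0$ there is then $c\in E^*$ with $\ord_bc=\langle\lambda,u_b\rangle/r_b$ for all $b$. The non-constant function $x^\lambda/c$ has no poles on $\wt W$, a contradiction. So let $v\neq v'$ appear on $W$ and lie over the same point $b$. By \eqref{eq:value} we have $u(v)/r(v)\neq u(v')/r(v')$.

Suppose that $b$ is not fixed by $\sigma$. Using $v$ and cancelling all contributions we get $p(1-1/r(v))\leq2$, so $r(v)=1$. Similarly $r(v')=1$. Now cancel all contributions using the conjugates of $v'$, and then replace $v'$ by $v$ at the point $b$ only. This gives $\langle\mu,u(v)-u(v')\rangle\geq-2m$, and we take $u=u(v)-u(v')$.

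Suppose that $b$ is fixed. One of $u(v)$, $u(v')$ is nonzero. Among the divisors which appear on $W$, lie over fixed points and have $u\neq0$, choose $v_1$ with $r_1=r(v_1)$ minimal. Let it lie over $b_1$. We claim that some divisor $v_2$ appearing on $W$ lies over a fixed point $b_2\neq b_1$ and has $r_2=r(v_2)\geq r_1$.

This is clear if $r_1=1$, so let $r_1>1$. Formula \eqref{eq:value} parametrizes the positive rational multiples of homogeneous divisors over $b_1$ by pairs $(u,r)\in N_\Q\times\Q_{>0}$. By \eqref{eq:discrepancy}, $a_W$ is a convex function of $(u,r)$, because $A$ is linear and the value on a subspace of $R$ is a minimum of linear functions. Averaging over the conjugates of $v_1$ we get $a_W(0,r_1)\leq1$. Let $v_0$ be the homogeneous divisor over $b_1$ with $u(v_0)=0$. Since $a_W(v_0)\geq1$, we obtain $r(v_0)\geq r_1>1$. Thus $v_0$ is not a fiber of $t\colon\T\to\G_m$, and $b_1\in\{0,\infty\}$. Let $b_2$ be the other one of these two points and let $v_2$ be a divisor over it which appears on $W$. If $u(v_2)\neq0$ then $r_2\geq r_1$ by minimality. If $u(v_2)=0$ then $v_2$ and $v_0$ are monomial valuations on $\T$ with opposite weights, so $r_2=r(v_0)\geq r_1$. The claim follows.

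Use $v_1$ and $v_2$ in \eqref{eq:sum} and cancel all contributions except that of $b_1$. We get
\[
\langle\mu,u(v_1)\rangle\geq-m(1+r_1/r_2)\geq-2m,
\]
and we take $u=u(v_1)$.
\end{proof}

\subsection{Conic bundles}

In the next proposition the frame has to be changed. This is the reason for allowing frames which are not split.

\begin{prop}[Conic bundles of Picard rank two]\label{prop:conic}
Let $W\to S$ be a Mori fiber space with $\C(W)=F$ and $\rho(W)=2$, such that $\C(S)=\C(M)^\sigma$ for some split frame. Suppose that $W$ is isomorphic in codimension one to a terminal weak Fano model $Z$. Then $Z$ is adapted to some frame.
\end{prop}

\begin{proof}
\emph{Step 1. The base.}
The variety $S$ is $\Q$-factorial of Picard rank one. It is of Fano type by \cite[Lemma 2.8]{PS}, hence Fano, and it is $\frac12$-lc by Theorem \ref{thm:HJL}. By Lemma \ref{lem:pencil} the model $S\times\P^1$ of $F=\C(S)(t)$ is adapted to the given frame. Let $\wt S$ be the normalization of $S$ in $\C(M)$. By Lemma \ref{lem:ordinary} its prime divisors are those of $T=\Spec\C[M]$, together with a nonempty finite set of toric divisors. Invariant units on $T$ are constant, so the prime divisors of $S$ below the toric ones are linearly independent in $\Cl(S)_\Q\cong\Q$. Hence the toric divisors form one orbit, given by primitive vectors $\sigma^ie\in N$.

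The map $\mu\mapsto(\langle\mu,\sigma^ie\rangle)_i$ embeds $M$ into $\wh M=\{(a_i)\in\Z^p:\sum a_i=0\}$. This is the character lattice of the torus of $\P^n$, whose coordinates $x_0,\dots,x_n$ are permuted cyclically by $\sigma$. Put $\Gamma=\Hom(\wh M/M,\C^*)$. The varieties $S$ and $\P^n/(\Gamma\rtimes\langle\sigma\rangle)$ are isomorphic in codimension one and are $\Q$-factorial of Picard rank one, so they are isomorphic. The covering $\P^n\to S$ is unramified in codimension one, because $e$ is primitive and $S\times\P^1$ is adapted.

Let $\wh\Gamma$ be the preimage of $\Gamma$ in the diagonal torus of $\mathrm{GL}_p$. Two monomials with the same character of $\wh\Gamma$ differ by an element of $M$. Since $M$ is wide,
\begin{equation}\label{eq:monomial}
\text{every $\wh\Gamma$-semi-invariant form of degree at most $3p$ is a scalar multiple of a monomial.}
\end{equation}

\emph{Step 2. Sections of low degree.}
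Since $\rho(W/S)=1$, every vertical prime divisor of $W$ is the full preimage of a prime divisor of $S$. Moreover, $W$ is smooth in codimension two and $W\to S$ has a rational section. So over a point of codimension one the fiber is an integral conic with a smooth rational point. It follows that, outside subsets of codimension at least two in $W$ and in $S$, the morphism $W\to S$ is a $\P^1$-bundle.

Let $\wh W$ be the normalization of $W$ in $\wh F=\C(\P^n)(t)$. Let $D$ and $H$ be the pull-backs to $\wh W$ of a rational section of $W\to S$ and of a hyperplane. The direct image of $\cO(D)$ gives a reflexive sheaf $\cE$ of rank two on $\P^n$, equivariant for $\Gamma\rtimes\langle\sigma\rangle$, and $\wh W$ agrees with $\P(\cE)$ in codimension one. Writing $\det\cE\cong\cO(k)$, we have
\[
-K_{\wh W}\sim2D+(p-k)H.
\]
The divisors $D$ and $K_{\wh W}$ are pulled back from $W$, so they are $\Q$-Cartier. A general pluri-anticanonical divisor of $Z$ gives an effective $\Theta\sim_\Q-\frac32K_{\wh W}$ with $\lfloor\Theta\rfloor=0$. Then $D-K_{\wh W}-\Theta\sim_\Q-\frac{p-k}2H$. Let $Q$ be the pull-back of $D-K_{\wh W}-\Theta$ to a log resolution $Y\to\wh W$. The push-forward of $K_Y+\lceil Q\rceil$ to $\wh W$ is $D$, and no exceptional divisor dominates $\P^n$. So the direct image of $\cO_Y(K_Y+\lceil Q\rceil)$ on $\P^n$ is a subsheaf of $\cE$ of rank two. By Lemma \ref{lem:generation}, for $d=\lfloor(p-k)/2\rfloor+p$ the sheaf $\cE(d)$ is generically generated by global sections. Its determinant has degree $k+2d\leq3p$.

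\emph{Step 3. A new frame.}
The space $H^0(\cE(d))$ is spanned by eigenvectors of $\wh\Gamma$. By \eqref{eq:monomial} the wedge product of any two eigenvectors is a scalar multiple of a monomial. Each eigenvector vanishes at one point of the generic fiber of $\wh W\to\P^n$. The set $\Sigma$ of these points is $\sigma$-stable and has at least two elements. We claim that there are eigenvectors $s_1,s_2$ in some $H^0(\cE(d'))$ such that
\begin{enumerate}[(i)]
\item $s_1\wedge s_2=x_0^{\kappa_0}\cdots x_n^{\kappa_n}$, with $\sum\kappa_i\leq9p$;
\item for $y=s_1/s_2$, the function $\sigma(y)/y$ is a scalar multiple of a Laurent monomial in $x_0,\dots,x_n$.
\end{enumerate}

If $|\Sigma|=2$ then $\sigma$ fixes both points of $\Sigma$. Let $s_1,s_2$ be eigenvectors vanishing at them. Then $\sigma(s_1)=\frac{\sigma(s_1)\wedge s_2}{s_1\wedge s_2}s_1$, and similarly for $s_2$. After rescaling $s_1$ we get (i) and (ii).

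If $|\Sigma|\geq3$, choose eigenvectors $e_1,e_2,e_3$ with distinct zeros, and put $s_1=(e_3\wedge e_2)e_1$ and $s_2=(e_1\wedge e_3)e_2$. These sections have the same character and satisfy (i) up to a scalar. At the zero of an eigenvector $e_4$ the function $y$ takes the value
\[
-\frac{(e_3\wedge e_2)(e_1\wedge e_4)}{(e_1\wedge e_3)(e_4\wedge e_2)}.
\]
The numerator and the denominator are scalar multiples of monomials. By the Pl\"ucker relation so is their difference. Hence this value lies in $\P^1(\C)$. Thus both $y$ and $\sigma(y)$ take constant values at three points of the generic fiber, so they differ by a M\"obius transformation with constant coefficients. It has finite order. Replacing $s_1,s_2$ by suitable $\C$-linear combinations we get $\sigma(y)\in\C^*y$. This proves the claim.

The field $\wh F=\C(\wh M)(y)$ is the function field of a torus with character lattice $\wh\Lambda=\wh M\oplus\Z$. The group $\Gamma$ acts on this torus by translations, and by (ii) $\sigma$ permutes its characters up to scalars. Let $\Lambda\subseteq\wh\Lambda$ be the lattice of $\Gamma$-invariant characters. Then $\wt F=\wh F^\Gamma=\C(\Lambda)$ and $\Lambda^0=\Lambda\cap\wh M=M$. As $\Lambda/\Lambda^\sigma\cong\Lambda^0$, this is a frame. We use it in the rest of the proof.

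\emph{Step 4. The height.}
Up to a scalar, the rational section $\omega^{-1}$ of $-K_{\wh W}$ equals $x_0\cdots x_n\,s_1s_2/(s_1\wedge s_2)$. By Cramer's rule a global section of $-mK_{\wh W}$ can be written as $(s_1\wedge s_2)^{-2m}\sum_j\varphi_js_1^js_2^{2m-j}$, where the $\varphi_j$ are forms on $\P^n$. So every $f\in L_m(Z)$ has the form
\[
f=\prod_ix_i^{-m(1+\kappa_i)}\sum_{j=0}^{2m}\varphi_j\,y^{j-m}.
\]
In particular, $f\in\C[\Lambda]$. Let $w_i\colon\wh\Lambda\to\Z$ be the exponent of $x_i$. On the exponents occurring in $f$ we have $w_i\geq-m(1+\kappa_i)$. These exponents form a $\sigma$-stable set, so by (i) the functional
\[
u=\frac1p\sum_iw_i\circ\sigma^i
\]
is at least $-10m$ on them. It vanishes on $\Lambda^\sigma$, because $\sum w_i=0$, and it restricts to $e$ on $\Lambda^0$. Hence it is a nonzero element of the lattice $N^\sharp$ of the new frame, and $\hgt_u(L_m(Z))\leq10m$. We conclude by Proposition \ref{prop:criterion}.
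\end{proof}

\subsection{Fibrations of adapted models}

\begin{lem}[The two possible bases]\label{lem:bases}
Let $W\to S$ be a Mori fiber space such that $W$ is adapted to a frame and $\dim S>0$. Then either $\C(S)=E^\sigma$, or $\C(S)=\C(M)^\sigma$ for some split frame.
\end{lem}

\begin{proof}
Let $\wt W\to\wt S\to S$ be the Stein factorization and put $K=\C(\wt S)$. This field is $\sigma$-stable and algebraically closed in $\wt F$, and $K^\sigma=\C(S)$. Since $R$ is factorial, the pull-back of a very ample divisor of $\wt S$ is linearly equivalent to a divisor all of whose components are homogeneous. By Lemma \ref{lem:ordinary} the space of sections of the latter is a graded subspace of $R$. So $K$ is generated by homogeneous elements of $R$. The degrees of the nonzero homogeneous elements of $K$ form a $\sigma$-stable subgroup $M'\subseteq M$. If $M'=0$ then $K=E$.

Assume that $M'\neq0$. Then $M'$ has finite index in $M$ and $[\wt F:K(t)]=[M:M']$. So $\dim S=n$ and $K\cap E=\C$. Since $\sigma$ acts non-trivially on $K$, we have $\wt F=FK$. Thus $\wt F$ is the function field of a conic over $K$.

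For $\lambda\in M'\cap\Lambda^0$ there is $c_\lambda\in E^*$, unique up to a scalar, such that $c_\lambda x^\lambda\in K$. If $b\in\P^1$ is fixed by $\sigma$, then the homomorphism $\lambda\mapsto\ord_bc_\lambda$ is $\sigma$-invariant, hence zero. Take any $\lambda\in\Lambda^0$ and $k\geq1$ with $k\lambda\in M'$. Suppose that $k\nmid\ord_bc_{k\lambda}$ for some $b$. Then $b$ is not fixed, and every place of $\wt F$ above the place $t=b$ of $K(t)$ is ramified. The same holds for all $p$ points of the orbit of $b$. This contradicts the Hurwitz formula for a curve of genus zero. So $c_{k\lambda}$ is a $k$-th power in $E$. As $K$ is algebraically closed in $\wt F$, we get $\lambda\in M'$.

We have shown that $\Lambda^0\subseteq M'\subseteq M$. Hence $M'\cong M$ and $[M:M']\in\{1,p\}$. We have $K\cong\C(M')$, and $\sigma$ acts on $\Spec\C[M']$ as a group automorphism followed by a translation. It has a fixed point, because $\sigma-1$ is an isogeny. Taking this point as the origin, we may assume that $\sigma$ permutes the characters. Finally, a fiber of $t$ gives a divisor of odd degree $p\,[M:M']$ on the generic fiber of $W\to S$. So this conic is a projective line, $F=\C(S)(t')$ for some $t'$, and $\wt F=\C(M')(t')$ is a split frame.
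\end{proof}

\section{Mori fiber structures and non-rationality}\label{sec:proofs}

\subsection{Standard Mori fiber spaces}

\begin{defn}[A standard Mori fiber space]
A Mori fiber space $W\to S$ with $\C(W)=F$ is \emph{standard} if one of the following holds:
\begin{enumerate}[(a)]
\item $S$ is a point and $W$ is adapted to some frame;
\item $\C(S)=E^\sigma$ for some frame;
\item $\C(S)=\C(M)^\sigma$ for some split frame.
\end{enumerate}
\end{defn}

\begin{thm}[Mori fiber structures]\label{thm:standard}
Suppose that $(\wt F,\sigma)$ admits a frame. Then every Mori fiber space with function field $F$ is standard. If its base is a point, then its class group has an element of order $p$. In particular, $F$ is not rational.
\end{thm}

\begin{proof}
Fix a frame and take a smooth model of $F$ on which $E^\sigma$ defines a morphism to $\P^1$. Its general fibers are dominated by tori. By \cite[Corollary 1.3.3]{BCHM} a relative MMP ends with a Mori fiber space $W\to S$ over $\P^1$. By Corollary \ref{cor:solid} we have $S=\P^1$. So a standard Mori fiber space exists. It remains to show, in the notation of Theorem \ref{thm:Sarkisov}, that if $W_1\to S_1$ is standard then so is $W_2\to S_2$.

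Assume first that $\dim B>0$. If $W_1\to S_1$ is of type (b) then $B=S_1$, and Corollary \ref{cor:solid} gives $S_2=B$. Suppose that it is of type (c). General fibers of $Z\to B$ are weak Fano, hence rationally connected \cite{Zha}. So general fibers of $S_1\to B$ are rationally connected. Corollary \ref{cor:solid}, applied to $S_1\times\P^1\to B\times\P^1$, shows that they are points. Thus $\dim B=n$ and $\C(S_2)=\C(B)=\C(S_1)$.

Assume now that $B$ is a point. Then $Z$ is a terminal weak Fano variety of Picard rank two. We claim that it is adapted to some frame. For type (a) we have $L_m(Z)\subseteq L_m(W_1)$, and the claim follows from Lemma \ref{lem:height} and Proposition \ref{prop:criterion}. For types (b) and (c) we have $\rho(W_1)=2$, so $Z\map W_1$ is an isomorphism in codimension one. The claim then follows from Lemma \ref{lem:pencil} and Proposition \ref{prop:conic}, respectively. Since $Z\map W_2$ extracts no divisors, $W_2$ is adapted too. By Lemma \ref{lem:bases} the Mori fiber space $W_2\to S_2$ is standard.

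Finally, let $W$ be adapted and write $\wt F=F(g^{1/p})$ with $g\in F$. The covering $\wt W\to W$ is unramified in codimension one, so $\dv_W(g)=pD$ for some Weil divisor $D$. Since $g$ is not a $p$-th power in $F$, the class of $D$ has order $p$. Hence $\P^p$ is not a model of $F$.
\end{proof}

\subsection{Monomial and linear quotients}

The relative class number of $\Q(\zeta)$ divides $h_p$, and by \cite[Theorem 4.20]{Was} its logarithm is asymptotic to $\frac14p\log p$. So $2^{11p}/h_p\to0$. By Proposition \ref{prop:count} wide ideals exist for all sufficiently large $p$.

\begin{proof}[Proof of Theorem \ref{thm:monomial}]
Let $M$ be a wide ideal and let $T=\Spec\C[M]$, with $\sigma$ acting as multiplication by $\zeta$ on $M$. Then $\C(M)(t)$, with $\sigma(t)=t$, has a split frame. By Theorem \ref{thm:standard} the variety $T/\langle\sigma\rangle\times\P^1$ is not rational. Hence neither is $T/\langle\sigma\rangle$.
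\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:retract}]
In the coordinates \eqref{eq:rep} the field $\wt F=\C(V)^\gamma$ equals $\C(\Lambda)$, where
\[
\Lambda=\Bigl\{(k_i)\in\Z^p:\ \sum_i k_ia^i\equiv0\pmod q\Bigr\},
\]
and $\sigma$ permutes the characters. We have $\Lambda^\sigma=\Z(1,\dots,1)$. The map $(k_i)\mapsto\sum k_i\zeta^i$ identifies $\Lambda/\Lambda^\sigma$ with the prime ideal $\mathfrak q=(q,\zeta-a)$. If $\mathfrak q$ is wide then this is a frame, and $\C(V)^G=\wt F^\sigma$ is not rational by Theorem \ref{thm:standard}.

The prime ideals above $q$ are Galois conjugate, so the wideness of $\mathfrak q$ depends only on $q$. The primes $q\equiv1\pmod p$ are those which split completely in $\Q(\zeta)$. By Chebotarev's theorem for the Hilbert class field, the ideals above them are equidistributed in the class group. So the relative density of the primes $q$ for which $\mathfrak q$ is wide equals the proportion of wide classes. By Proposition \ref{prop:count} it is at least $1-2^{11p}/h_p$. This proves the theorem. The corollary follows from Saltman's result recalled in the introduction.
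\end{proof}

Some condition on the class of $\mathfrak q$ is necessary, as the following known case shows; cf.\ \cite{Hae,KZ}.

\begin{example}[The principal class]
Suppose that $\mathfrak q$ is principal. Then $\Lambda^0\cong\Z[\zeta]$ is isomorphic to the character lattice of the torus of $\P^{n}$, with $\sigma$ permuting the coordinates cyclically. So $\P(V)/G$ is birational to $\P^{n}/\langle\sigma\rangle$. The latter is toric, because $\sigma$ is diagonalizable. By Hilbert's Theorem 90 the variety $V/G$ is birational to $\P(V)/G\times\P^1$, hence it is rational. Thus for every large $p$ both rational and non-rational quotients $V/G$ occur for sets of primes $q$ of positive density.
\end{example}

\end{document}
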